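\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\rH}{\mathrm H}
\newcommand{\rT}{\mathrm T}
\newcommand{\rZ}{\mathrm Z}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Cer}{\mathrm{Cer}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\vol}{vol}
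\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ob}{ob}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{The real integral Hodge conjecture for one-cycles on Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Beckmann and de Gaay Fortman, every complex Jacobian satisfies the integral Hodge conjecture for one-cycles. We determine for which topological types of real curves the real analogue is true. It holds for all Jacobians of a given type if and only if the genus is at most three or the real locus of the Jacobian is connected. Modulo torsion, the only exceptions are the curves of odd genus at least five without real points, for which the minimal class is generically not algebraic. We compute the cokernel of the cycle class map for generic curves of genus at most five, and for generic curves of any genus with at most two ovals.
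\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over $\RR$, and let $G=\Gal(\CC/\RR)=\{1,\sigma\}$. The equivariant cohomology class of a curve on $X$ is subject to a Hodge-theoretic constraint and to a topological one. Following Benoist and Wittenberg \cite{BW20}, we take the classes that meet both constraints as the target of the cycle class map
\[
\cl\colon \CH_1(X)\to \Hdg^{2n-2}_G(X(\CC),\ZZ(n-1))_0 .
\]
Write $\rZ(X)$ for its cokernel. One says that $X$ satisfies the \emph{real integral Hodge conjecture for one-cycles} if $\rZ(X)=0$. An abelian variety $A$ of dimension $g$ satisfies it \emph{modulo torsion} if $\CH_1(A)$ maps onto $\Hdg^{2g-2}(A(\CC),\ZZ(g-1))^G$.

Over $\CC$, Beckmann and de Gaay Fortman proved the integral Hodge conjecture for one-cycles on every Jacobian (\cite{BdGF23}, \cite[Theorem 7.2]{dGF22}). It fails on a very general principally polarized abelian variety of dimension at least four \cite{EdGFS25}. In his thesis \cite{dGF22}, de Gaay Fortman obtained real versions modulo torsion; see also \cite{dGF24}. He showed that a principally polarized real abelian variety $(A,\theta)$ satisfies the conjecture modulo torsion exactly when the minimal class $\gamma=\theta^{g-1}/(g-1)!$ is the class of a real cycle \cite[Theorem 8.20]{dGF22}. He established the conjecture modulo torsion for Jacobians of curves with a real point, and for all abelian threefolds \cite[Corollary 8.21, Theorem 8.3]{dGF22}. He also isolated the two obstacles to going further: torsion classes, and curves without real points. Both stand in the way of the following:

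\begin{question}\label{question}
Does the Jacobian of a real curve satisfy the real integral Hodge conjecture for one-cycles?
\end{question}

We answer Question \ref{question} for each topological type. By a \emph{real curve} we mean a smooth, projective, geometrically connected curve over $\RR$, and its \emph{ovals} are the components of its real locus. A real or complex curve is \emph{generic} if its moduli point lies on no proper closed subvariety of $M_g$ defined over $\overline{\QQ}$. In every component of the moduli space of real curves, the generic ones form the complement of a countable union of nowhere dense analytic subsets.

\begin{theorem}\label{main}
Let $C$ be a real curve of genus $g\ge2$ with $s$ ovals.
\begin{enumerate}
\item If $g\le3$, or $s=1$, or $s=0$ and $g$ is even, then $J(C)$ satisfies the real integral Hodge conjecture for one-cycles. In every other case, the conjecture fails for $J(C)$ when $C$ is generic.
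\item The conjecture holds for $J(C)$ modulo torsion unless $s=0$ and $g\ge5$ is odd. In that case, if $C$ is generic, the image of $\CH_1(J(C))$ in $\rH^{2g-2}(J(C)(\CC),\ZZ)$ is generated by $2\gamma$.
\end{enumerate}
\end{theorem}

The conditions on $s$ in part (1) say that $J(C)(\RR)$ is connected. Our second result measures the failure in the other cases.

\begin{theorem}\label{defect}
Let $C$ be a generic real curve of genus $g\ge4$ with $s$ ovals. Then $\rZ(J(C))\cong(\ZZ/2)^z$, where:
\begin{enumerate}
\item If $s=0$ and $g$ is odd, then $z=g$.
\item If $s=2$, then $z=g-1$ when $C(\CC)\setminus C(\RR)$ is disconnected, and $z=g-2$ otherwise.
\item If $s\ge3$, then $z\ge(s-1)\left(\binom{s-1}{2}+g-s\right)$, with equality for $g\le5$.
\end{enumerate}
\end{theorem}

For instance, $z=2,4,9,20$ in genus four for $s=2,3,4,5$. For $g\ge6$ and $s\ge3$ we prove only the lower bound, and we do not know the exact value of $z$.

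The cycles needed for these theorems are supplied by the next result. Here $F^\bullet$ is the Hochschild--Serre filtration, whose first step $F^1$ is the torsion subgroup.

\begin{theorem}\label{small}
Let $A$ be a real abelian variety of dimension $g\ge2$.
\begin{enumerate}
\item If $g=3$, then $\rZ(A)=0$.
\item If $g\le5$ and $A$ is principally polarized, then $F^2\Hdg^{2g-2}_G(A(\CC),\ZZ(g-1))_0$ is algebraic.
\end{enumerate}
\end{theorem}

Part (1) removes the words ``modulo torsion'' from \cite[Theorem 8.3]{dGF22}. For $g=3$, part (2) is contained in \cite[Theorem 8.8]{dGF22}. We also obtain a real form of the density theorem \cite[Theorem 7.3]{dGF22}, torsion classes included.

\begin{corollary}\label{density}
For every $g\ge2$, the principally polarized real abelian varieties that satisfy the real integral Hodge conjecture for one-cycles are dense in $\mathcal A_g(\RR)$.
\end{corollary}

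The obstructions come from complex geometry. For a point $p$ of a complex curve $C$, let $C_p\subset J(C)$ be the image of $x\mapsto[x-p]$, and put $C_p^-=(-1)C_p$. Let $\AJ$ be the Abel--Jacobi map.

\begin{theorem}\label{complex}
Let $C$ be a generic complex curve of genus $g\ge4$, and let $Z$ be a homologically trivial one-cycle on $J(C)$. There exist $n\in\ZZ$ and $y\in J(C)$ such that
\[
\AJ(Z)=n\cdot\AJ(C_p-C_p^-)+\AJ\big((C_p+y)-C_p\big).
\]
\end{theorem}

It is essential that this holds integrally, since both torsion and the parity of $n$ matter over $\RR$. The proofs are organized in three steps.
\begin{enumerate}
\item We find a basis of the torsion classes and detect them on the real locus (Section \ref{sec:torsion}).
\item We approximate equivariant maps from surfaces by real algebraic curves (Section \ref{sec:small}). In dimension three we use the deformation argument of Colombo and Pirola \cite{CP90}, whose real version is \cite[Chapter 3]{dGF22}. In dimensions four and five we use Wirtinger's double covers. Weak approximation plays the part that Hecke orbits play in \cite[Chapter 8]{dGF22}. Producing integral classes from dense Hodge loci is an idea of Voisin \cite{Voi06}.
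\item We prove Theorem \ref{complex} (Sections \ref{sec:normal} and \ref{sec:complex}) and apply it to real cycles (Section \ref{sec:real}). We follow the infinitesimal method of Green and Voisin \cite{Gre89}, which Fakhruddin applied to generic abelian varieties \cite{Fak96}. The infinitesimal invariant of the Ceresa cycle $C_p-C_p^-$ was studied by Collino and Pirola \cite{CoP95}. Hain \cite{Hai95} classified, up to torsion, the normal functions on level covers of $M_g$, whereas we must allow arbitrary ramified covers. Controlling torsion by degeneration is in the spirit of Bloch and Esnault \cite{BE96}.
\end{enumerate}

\section{Torsion classes on real abelian varieties}\label{sec:torsion}

\subsection{Generalities}
Let $A$ be a real abelian variety of dimension $g\ge2$ and let $\Lambda=\rH_1(A(\CC),\ZZ)$, so that $A(\CC)=\Lambda_\RR/\Lambda$ as a $G$-space. Put $\rH(A)=\rH^{2g-2}_G(A(\CC),\ZZ(g-1))$. By Poincar\'e duality, the terms of the Hochschild--Serre spectral sequence that contribute to $\rH(A)$ are
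\[
E_2^{p,\,2g-2-p}=\rH^p(G,\wedge^{p+2}\Lambda(1)),\qquad\text{where }\ \wedge^n\Lambda(1)=(\wedge^n\Lambda)\otimes\ZZ(1).
\]
Let $\rho$ generate $\rH^1(G,\ZZ(1))$. Modulo $2$, a class $\alpha\in\rH(A)$ restricts on $A(\RR)$ to $\sum\alpha_i\rho^{2g-2-i}$ with $\alpha_i\in\rH^i(A(\RR),\FF_2)$. Steenrod squares of positive degree vanish on a union of tori. Hence the topological condition of \cite{BW20} (see \cite[Definition 8.11]{dGF22}) says that $\alpha_i=0$ for $i\ne g-1$. Let $\rH(A)_0$ be the subgroup that it defines, and let $\rT(A)$ be the torsion subgroup of $\rH(A)_0$. The Poincar\'e dual of $\alpha_{g-1}$ defines a map
\[
\psi\colon\rH(A)_0\to\rH_1(A(\RR),\FF_2).
\]
For a cycle $Z$, the class $\psi(Z):=\psi(\cl Z)$ is its Borel--Haefliger class \cite[Theorem 1.18]{BW20}. Thus $\psi(f_*D)=f_*[D(\RR)]$ for a morphism $f\colon D\to A$ from a real curve.

\subsection{A basis}\label{subsec:basis}
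Let $2^r$ be the order of $\pi_0=\pi_0(A(\RR))$. The lattice $\Lambda$ has a basis
\[
a_i,\ b_i\quad(1\le i\le r),\qquad e_k,\ \sigma e_k\quad(1\le k\le g-r),
\]
with $\sigma a_i=a_i$ and $\sigma b_i=-b_i$ \cite[Chapter IV, Example 3.1]{vH00}. The points $b_j/2$ give a basis of $\pi_0=\rH^1(G,\Lambda)$. The $a_i$ and the $u_k=e_k+\sigma e_k$ form a basis of $\Lambda^G$, and
\[
\rH_\bullet(A(\RR),\FF_2)=\FF_2[\pi_0]\otimes\wedge^\bullet(\Lambda^G/2).
\]
Put $x_j=1+[b_j/2]\in\FF_2[\pi_0]$ and $x_J=\prod_{j\in J}x_j$. Let $\mm=(x_1,\dots,x_r)$ be the augmentation ideal.

\begin{proposition}\label{basis}
\begin{enumerate}
\item The map $\rH(A)_0\to(\wedge^2\Lambda(1))^G$ is surjective with kernel $\rT(A)$.
\item The map $\psi$ is injective on $\rT(A)$. The classes $x_Ja_i$ with $|J|\ge2$ and $x_Ju_k$ with $|J|\ge1$ form a basis of $\psi(\rT(A))$.
\item We have $\psi(F^2\rT(A))=\mm\cdot\psi(\rT(A))$ and $\dim\rT(A)/F^2\rT(A)=r\left(\binom r2+g-r\right)$.
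\end{enumerate}
In particular, $\rT(A)=0$ if $r=0$, and $F^2\rT(A)=0$ if $r=1$.
\end{proposition}

\begin{proof}
Let $Y_{IJK}\subset A(\CC)$ be the subtorus spanned by the $a_i$, $b_j$, $e_k$, $\sigma e_k$ with $i\in I$, $j\in J$, $k\in K$. It is $G$-stable of dimension $n=|I|+|J|+2|K|$, and $\sigma$ multiplies its orientation by $(-1)^{|J|+|K|}$. Up to sign, $\sigma$ exchanges in pairs all monomials in our basis other than the $[Y_{IJK}]$. So $\wedge^n\Lambda$ is the direct sum of a free $\ZZ[G]$-module and the modules $\ZZ\cdot[Y_{IJK}]$. It follows that, for $n\ge3$, the classes $\rho^{n-2}[Y_{IJK}]$ with $|I|+|K|$ odd form a basis of $\rH^{n-2}(G,\wedge^n\Lambda(1))$. For $n=2$ they generate $(\wedge^2\Lambda(1))^G$ modulo norms.

Using the equivariant fundamental class of $Y_{IJK}$, lift these elements to
\[
c_{IJK}=\rho^{n-2}[Y_{IJK}]\in F^{n-2}\rH(A).
\]
Those with $n\ge3$ generate $F^1\rH(A)$, which is therefore the torsion subgroup. The equivariant normal bundle of $Y_{IJK}$ is constant. By the excess intersection formula, the restriction of $c_{IJK}$ to $A(\RR)$ thus has a single non-zero component, Poincar\'e dual to
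\[
[Y_{IJK}^G]=x_J\,a_I\wedge u_K\in\rH_{|I|+|K|}(A(\RR),\FF_2).
\]
These homology classes are linearly independent. Hence the $c_{IJK}$ with $n\ge3$ form a basis of $F^1\rH(A)$, and those with $|I|+|K|=1$ form a basis of $\rT(A)$. Among the latter, those with $n\ge4$ span $F^2\rT(A)$. This proves (2) and (3). For (1), the $c_{IJK}$ with $n=2$ lie in $\rH(A)_0$, and norms lift to corestrictions, which vanish modulo $2$ on $A(\RR)$.
\end{proof}

\subsection{The Abel--Jacobi map}
Let $D=\partial\Xi$ be a piecewise smooth $2$-boundary on the torus $\Lambda_\RR/\Lambda$. Integrating translation-invariant $3$-forms over $\Xi$ gives an element
\[
\AJ(D)\in\wedge^3\Lambda\otimes\RR/\ZZ.
\]
For an algebraic cycle this is the invariant of Griffiths, with the intermediate Jacobian viewed as a real torus, as in \cite{Har83}. If $D$ is a $2$-cycle of class $\beta\in\wedge^2\Lambda$, then $\AJ((D+y)-D)=\beta\wedge y$. Conjugation of complex one-cycles on $A$ corresponds to the action of $G$ on $\wedge^3\Lambda(1)\otimes\RR/\ZZ$. We recall the following compatibility; compare \cite{dGF24}.

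\begin{lemma}\label{compat}
Let $Z$ be a real one-cycle on $A$ such that $Z_\CC$ is homologically trivial. The class of $\cl(Z)$ in $\rT(A)/F^2\rT(A)\subset\rH^1(G,\wedge^3\Lambda(1))$ is the image of $\AJ(Z)$ under the connecting homomorphism
\[
\partial_G\colon(\wedge^3\Lambda(1)\otimes\RR/\ZZ)^G\to\rH^1(G,\wedge^3\Lambda(1)).
\]
\end{lemma}

\begin{proof}
Equivariant Poincar\'e duality \cite{vH00} identifies $\rH(A)$ with a hypercohomology group of $G$ with coefficients in the twisted chain complex of $A(\CC)$. There, $\cl(Z)$ is represented by the invariant cycle $Z(\CC)=\partial\Xi$. Subtracting the coboundary of $\Xi$ shows that its image in $\rH^1(G,\wedge^3\Lambda(1))$ is the class of the $3$-cycle $\sigma\Xi-\Xi$, for the twisted action. This is $\partial_G\AJ(Z)$.
\end{proof}

\section{Curves on real abelian varieties of small dimension}\label{sec:small}

This section contains the proofs of Theorem \ref{small} and Corollary \ref{density}.

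\subsection{Approximating symmetric surfaces}
A \emph{symmetric surface} is a closed, connected, oriented surface $\Sigma$ with an orientation-reversing involution $\sigma$ that has a fixed point. Assume that its genus is at least two. Then $\sigma$ acts anti-holomorphically on the Teichm\"uller space of $\Sigma$. The fixed locus is non-empty, and consists of the classes of complex structures that turn $(\Sigma,\sigma)$ into a real curve \cite{SS89}. We will use that a non-empty fixed locus of an anti-holomorphic involution of a connected complex manifold lies in no proper closed analytic subset.

Let $\gamma_\Sigma\in\wedge^2\rH_1(\Sigma,\ZZ)$ be the cup product form. Call an equivariant linear map $\varphi\colon\rH_1(\Sigma,\RR)\to\Lambda_\RR$ \emph{realizable} if $\varphi^*\rH^{1,0}(A)\subset\rH^{1,0}(\Sigma)$ for one of these complex structures.

\begin{lemma}\label{approx}
Let $F\colon\Sigma\to A(\CC)$ be an equivariant continuous map, and put $\beta=F_*[\Sigma]$. Let $S$ be a smooth $\QQ$-rational subvariety of the affine space $\Hom_G(\rH_1(\Sigma,\QQ),\Lambda_\QQ)$ that contains $F_*$ and on which $(\wedge^2\varphi)(\gamma_\Sigma)=\beta$. Suppose that a non-empty open subset of $S(\RR)$ consists of realizable maps. Then there is a real one-cycle $Z$ on $A$ such that
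\[
[Z_\CC]=n^2\beta\ \text{ with $n$ odd},\qquad\text{and}\qquad\psi(Z)=F_*[\Sigma^G].
\]
\end{lemma}

\begin{proof}
After a translation, $F(p_0)=0$ for some $p_0\in\Sigma^G$. Since $S$ is smooth and rational, $S(\QQ)$ is dense in $S(\RR)\times S(\QQ_2)$. Choose a realizable $\varphi\in S(\QQ)$ that is $2$-integral and congruent to $F_*$ modulo $2$. Choose $n$ odd such that $n\varphi$ is integral. For a real curve $D$ with $D(\CC)=\Sigma$, the map $n\varphi$ is an equivariant morphism of Hodge structures. It is thus induced by a real morphism $f\colon D\to A$ with $f(p_0)=0$. Put $Z=f_*D$.

It remains to see that $f_*[\Sigma^G]=F_*[\Sigma^G]$. Let $O$ be a component of $\Sigma^G$ and let $c$ be a path from $p_0$ to $O$. The component of $A(\RR)$ that contains $F(O)$ is the class of $F_*[c-\sigma c]$ in $\rH^1(G,\Lambda)$. The homology class of $F(O)$ in that component is $F_*[O]\in\Lambda^G/2$. Neither changes when we replace $F$ by $f$, because $f_*-F_*$ is twice an integral equivariant map.
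\end{proof}

\subsection{Threefolds}

\begin{proof}[Proof of Theorem \ref{small}(1)]
By \cite[Theorem 8.3]{dGF22}, it suffices to show that $\rT(A)$ is algebraic. By Proposition \ref{basis}, the space $\psi(\rT(A))$ is spanned by classes $[Y^G]+[(Y+y)^G]$. Here $y\in A(\RR)$, and $Y$ is a real translate of a two-dimensional $G$-stable subtorus whose orientation is reversed by $\sigma$. We must realize such a class by a homologically trivial real cycle.

\emph{Step 1: The surface.} Let $D\subset A$ be a smooth real complete intersection curve through $0$, of class $\beta$. Attach $Y$, and $Y+y$ with its orientation reversed, to $D(\CC)$ by pairs of conjugate tubes at non-real points. We obtain a symmetric surface $\Sigma$ of genus $h\ge3$ and an equivariant map $F\colon\Sigma\to A(\CC)$ with
\[
F_*[\Sigma]=\beta,\qquad F_*[\Sigma^G]=[D(\RR)]+[Y^G]+[(Y+y)^G].
\]
Let $S$ be the variety of all equivariant $\varphi$ with $(\wedge^2\varphi)(\gamma_\Sigma)=\beta$. Both $\gamma_\Sigma$ and $\beta$ are non-degenerate and anti-invariant. In suitable rational bases of the eigenspaces of $\sigma$, the variety $S$ is therefore the set of pairs $(P,Q)$ of $3\times h$ matrices with $PQ^t=I_3$. This is an affine space bundle over the variety of matrices $P$ of rank three, so it is smooth and rational.

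\emph{Step 2: The period map.} Let $\mathcal P$ be the connected manifold of tuples $(t,\eta_1,\eta_2,\eta_3)$, where $t$ lies in the Teichm\"uller space of $\Sigma$ and the $\eta_i$ are independent holomorphic one-forms. Let $\mathcal I$ be the manifold of independent isotropic triples in $\rH^1(\Sigma,\CC)$. Both have dimension $6h-3$. The natural map $\mathcal P\to\mathcal I$ commutes with the anti-holomorphic involutions given by $\eta\mapsto\sigma^*\bar\eta$.

A tangent vector in the kernel of its differential is determined by its Kodaira--Spencer class $\xi$, and satisfies $\xi\cdot\eta_i=0$ in $\rH^1(\OO)$ for all $i$. So the map is a local isomorphism wherever
\begin{equation}\label{noether}
\langle\eta_1,\eta_2,\eta_3\rangle\otimes\rH^0(K)\to\rH^0(K^2)\quad\text{is surjective.}
\end{equation}
For some point of $\mathcal P$ the kernel of this multiplication map is $\wedge^2\langle\eta_1,\eta_2,\eta_3\rangle$, by \cite[proof of Theorem 3]{CP90}. At that point \eqref{noether} holds for dimension reasons. Hence it holds outside a proper analytic subset, and so at some fixed point $(t,\eta)$. Near this point, $\mathcal P^G\to\mathcal I^G$ is a local diffeomorphism.

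\emph{Step 3: Realizable maps.} The positive definite hermitian forms $i\gamma_\Sigma(\eta,\bar\eta')$ and $i\beta(\zeta,\bar\zeta')$ take real values on holomorphic forms defined over $\RR$. So we may assume that the $\eta_i$ are orthonormal, and choose an orthonormal basis $\zeta_1,\zeta_2,\zeta_3$ of $\rH^0(A,\Omega^1_{A/\RR})$. The rule $\varphi_0^*\zeta_i=\eta_i$, $\varphi_0^*\bar\zeta_i=\bar\eta_i$ defines a point $\varphi_0\in S(\RR)$. For any $\varphi\in S(\RR)$, the triple $(\varphi^*\zeta_i)_i$ lies in $\mathcal I^G$, since $\beta$ is a Hodge class. By Step 2, every $\varphi$ near $\varphi_0$ is realizable.

Lemma \ref{approx} now gives $Z$ and $n$. The cycle $Z-n^2D$ is homologically trivial, and its Borel--Haefliger class is $[Y^G]+[(Y+y)^G]$.
\end{proof}

\subsection{Fourfolds and fivefolds}

\begin{proof}[Proof of Theorem \ref{small}(2)]
Let $\langle\ ,\ \rangle$ be the polarization on $\Lambda$. We use the normal form of \cite[Chapter IV, Theorem 4.1]{Sil89}. It shows that $\Lambda$ is an orthogonal sum of planes $\ZZ a_i\oplus\ZZ b_i$ with $\langle a_i,b_i\rangle=1$, and of homology lattices of real curves of genus one or two with a single oval. We take the $e_k$ in the sum $\Lambda_0$ of the latter lattices.

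Form the equivariant connected sum of the corresponding surfaces at real points lying over $0$. This gives a symmetric surface $X$ of genus $g$ and an equivariant map $f_0\colon X\to A(\CC)$ that induces a symplectic isomorphism on $\rH_1$. We have
\[
\chi:=f_{0*}[X^G]=\sum_ix_ia_i+w,\qquad w\in\Lambda_0^G/2 .
\]
Let $H$ be the group of equivariant symplectic automorphisms of $\Lambda$. It acts on $A(\CC)$.

\emph{Step 1: Let $h\in H$, put $f=h\circ f_0$, and let $p\ne q$ be points of $X^G$. There is a real cycle $Z$ with $[Z_\CC]=2n^2\gamma$, $n$ odd, and $\psi(Z)=(1+[f(p)+f(q)])\,h_*\chi$.}

Deform $f$ equivariantly so that it is constant on small invariant discs around $p$ and $q$, and remove these discs. Take two copies of the resulting surface. Glue the boundary circle at $p$ of each copy to the boundary circle at $q$ of the other, using the same equivariant orientation-reversing map twice. The result is a symmetric surface $\Sigma$ of genus $2g+1$. Exchanging the copies defines a free involution $\iota$ that commutes with $\sigma$. Let $F\colon\Sigma\to A(\CC)$ be $f$ on the first copy and $f(p)+f(q)-f$ on the second. Then
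\[
F_*\iota_*=-F_*,\qquad F_*[\Sigma]=2\gamma,\qquad F_*[\Sigma^G]=(1+[f(p)+f(q)])\,h_*\chi,
\]
and $F^*$ identifies $\rH^1(A(\CC),\QQ)$ with the $\iota$-anti-invariant part of $\rH^1(\Sigma,\QQ)$.

The Prym construction thus defines an equivariant holomorphic map from the Teichm\"uller space of $\Sigma/\iota$ to the Siegel space $\mathbb H$ of $\Lambda$. For $g\le5$, the Prym map to $\mathcal A_g$ is dominant, by a theorem of Wirtinger (see \cite{Bea77}). So our map is a submersion at some fixed point, and the Prym periods of fixed points fill a non-empty open subset of $\mathbb H^G$.

Let $S$ be the variety of maps $k\circ F_*$, where $k$ runs through the centralizer of $\sigma$ in $\Sp(\Lambda_\QQ)$. This centralizer is isomorphic to $\GL_g$, and its real points act transitively on $\mathbb H^G$. The map $k\circ F_*$ is realizable whenever $k^{-1}$ moves the period point of $A$ into the above open set. Hence Lemma \ref{approx} applies.

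\emph{Step 2: Every element of $\mm\cdot h_*\chi$ is the Borel--Haefliger class of a homologically trivial real cycle.}

The points $f(p)+f(q)$ generate $\pi_0$. By Step 1 and translation, each element of $\mm\cdot h_*\chi$ equals $\psi(Z)$ for a cycle $Z$ of class $2m\gamma$, $m\in\ZZ$. Taking $p$ and $q$ on the same oval gives a cycle $Z_0$ of class $2n^2\gamma$, with $n$ odd and $\psi(Z_0)=0$. Replace $Z$ by $n^2Z-mZ_0$.

\emph{Step 3: The $\FF_2[\pi_0]$-module $M$ generated by the orbit $H\cdot\chi$ contains $\psi(\rT(A))$.}

For $i\ne j$, let $h_{ij}\in H$ send $a_i$ to $a_i+a_j$ and $b_j$ to $b_j-b_i$, and fix the other basis vectors. It sends $x_j$ to $x_i+x_j+x_ix_j$, so that $h_{ij*}\chi-\chi=x_ix_ja_j$. Applying $h_{jl}$ to this element, for $l\notin\{i,j\}$, shows that also $x_ix_ja_l\in M$. Next, the map
\[
v\mapsto v+\langle v,u_k\rangle b_j+\langle v,b_j\rangle u_k
\]
belongs to $H$. It sends $a_j$ to $a_j+u_k$, and it fixes the other $a_i$, all $b_i$ and $\Lambda_0^G$. So it sends $\chi$ to $\chi+x_ju_k$. The claim follows from Proposition \ref{basis}(2).

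By Step 3 and Proposition \ref{basis}(3), we have $\psi(F^2\rT(A))\subset\mm M$. Step 2 and the injectivity of $\psi$ on $\rT(A)$ finish the proof.
\end{proof}

\subsection{Density}

\begin{proof}[Proof of Corollary \ref{density}]
By the normal form used above, each component of $\mathcal A_g(\RR)$ contains a polarized product $A_0$ of elliptic curves and of abelian surfaces with connected real locus. The real integral Hodge conjecture holds for divisors \cite[Proposition 2.8]{BW20}, so the minimal class $\gamma_0$ of $A_0$ is algebraic. Choose the basis of Section \ref{subsec:basis} compatibly with the product. Each class $x_jx_la_i$ or $x_ju_k$ then comes from a subproduct of dimension at most three. By Theorem \ref{small}(1), the case of divisors, and translation, $\rT(A_0)$ is algebraic.

Fix two distinct odd primes larger than $g$. Consider the $(A,\theta)$ that admit an isogeny $\phi\colon A_0\to A$ with $\phi^*\theta=m\theta_0$, where $m$ is a product of powers of these primes. They are dense in the component of $A_0$ by \cite[Theorem 8.5]{dGF22}. Since $\phi_*\phi^*$ is multiplication by an odd integer, $\rT(A)=\phi_*\rT(A_0)$ is algebraic. Both $m\gamma=\phi_*\gamma_0$ and $(g-1)!\,\gamma=\theta^{g-1}$ are algebraic, and hence so is $\gamma$. We conclude by \cite[Theorem 8.20]{dGF22}.
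\end{proof}

\section{Normal functions on Teichm\"uller space}\label{sec:normal}

In Sections \ref{sec:normal} and \ref{sec:complex} we work over $\CC$ and assume that $g\ge4$. Our aim here is Proposition \ref{rankone}, which bounds the space of solutions of the differential equation satisfied by normal functions.

\subsection{The set-up}
Fix a closed oriented surface of genus $g$, with first homology group $\Lambda$ and mapping class group $\Gamma$. Let $a_i,b_i$ now denote a symplectic basis of $\Lambda$, with dual basis $\alpha_i,\beta_i$. Put
\[
\gamma=\sum_ia_i\wedge b_i,\qquad V=\wedge^3\Lambda/\gamma\wedge\Lambda,\qquad P=V^\vee\subset\wedge^3\Lambda^\vee .
\]
The map $\gamma\wedge-$ embeds $\Lambda$ as a direct summand of $\wedge^3\Lambda$. Let $\TT$ be the non-hyperelliptic locus in Teichm\"uller space. Its complement has complex codimension $g-2\ge2$, so $\TT$ is simply connected. The lattice $P$ carries a variation of Hodge structure of weight three over $\TT$, and $V_\RR\cong(F^2P_t)^\vee$ for each $t$.

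Let $\cS$ be the sheaf of holomorphic sections $\tilde\nu$ of $(F^2P)^\vee$ such that
\begin{equation}\label{horizontal}
d\langle\tilde\nu,\Omega\rangle=\langle\tilde\nu,\nabla\Omega\rangle\quad\text{for all local sections $\Omega$ of $F^3P$.}
\end{equation}
By Griffiths transversality for normal functions, $\cS$ contains the local lifts of the Abel--Jacobi invariant of any family of homologically trivial one-cycles. It also contains the elements of $V_\CC$, which we call \emph{flat}. The representation $V_\CC$ is irreducible and non-trivial for every finite index subgroup of $\Gamma$. In particular, $V_\CC\to\cS(\TT)$ is injective.

Let $C$ be the curve at $t\in\TT$, with canonical bundle $K$. Put $E=\rH^0(K)$ and $W=E^\vee$. The basis $\omega_i=\alpha_i+\sum_j\tau_{ij}\beta_j$ of $E$ and its dual basis $w_i$ trivialize $E$ and $W$ over $\TT$. By Rauch's formula, we can identify $T_t^\vee\TT$ with $\rH^0(K^2)$ so that $d\tau_{ij}=\omega_i\omega_j$. The section $\kappa=\sum\omega_i\otimes w_i$ of $K\otimes W$ gives an exact sequence
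\begin{equation}\label{euler}
0\to K^{-1}\to W\otimes\OO_C\to Q\to0 .
\end{equation}
Define
\[
\mu\colon E\otimes\wedge^2W\to\rH^0(K^2)\otimes\wedge^3W,\quad\mu(\phi)=\kappa\wedge\phi,\qquad\text{and}\qquad R_1=\operatorname{Im}(\mu).
\]
The kernel of $\mu$ is $\kappa\wedge\rH^0(Q)$. The map $\rH^1(K^{-1})\to W\otimes\rH^1(\OO_C)$ is injective by Max Noether's theorem, so $\rH^0(Q)=W$. Thus $\operatorname{Ker}(\mu)=\kappa\wedge W$, and $R_1$ is a vector bundle on $\TT$.

A linear form $\ell$ on $F^2\wedge^3\Lambda_\CC^\vee$ amounts to a pair $(f,\phi)$, where $f=\ell|_{\wedge^3E}\in\wedge^3W$ and
\[
\phi=\sum_j\omega_j\otimes\ell(\beta_j\wedge-)\in E\otimes\wedge^2W.
\]
It vanishes on $F^2P$ exactly when it comes from $\gamma\wedge\Lambda_\CC$, that is, when $f=0$ and $\phi\in\kappa\wedge W$. Since $\nabla\omega_i=\sum_jd\tau_{ij}\beta_j$, equation \eqref{horizontal} reads $df=\mu(\phi)$. Consequently, $\tilde\nu\mapsto f$ identifies $\cS$ with the sheaf of holomorphic $\wedge^3W$-valued functions that satisfy
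\begin{equation}\label{pde}
df\in R_1 .
\end{equation}

\subsection{Leading terms}
We view elements of $\Sym^k\rH^0(K^2)\otimes\wedge^3W$ as symmetric sections $\Phi(p_1,\dots,p_k)$ on $C^k$. For $k\ge1$, let $R_k$ be the space of those that lie in $R_1$ as a function of $p_1$. If a solution of \eqref{pde} has order at least $k$ at $t$, then its $k$-th derivative at $t$ lies in $R_k$. For $0\le k\le3$, put
\[
L_k=\big\{\kappa(p_1)\wedge\dots\wedge\kappa(p_k)\wedge v(p_1,\dots,p_k)\ \big|\ v\in\wedge^kE\otimes\wedge^{3-k}W\big\}.
\]
Thus $L_0=\wedge^3W$ and $L_1=R_1$.

\begin{lemma}\label{flat}
The space $L_k$ consists of the $k$-th derivatives at $t$ of the flat solutions of order at least $k$ at $t$.
\end{lemma}

\begin{proof}
Put $b_j'=b_j-\sum_i\tau_{ij}(t)a_i$. The period map $\Lambda_\CC\to W$ sends $a_i$ to $w_i$. It sends $b'_j$ to the function $\sum_i(\tau_{ij}-\tau_{ij}(t))w_i$, whose derivative at $t$ is $\omega_j\kappa$. So the flat solution attached to $b'_{j_1}\wedge\dots\wedge b'_{j_k}\wedge a_I$ has order at least $k$, and its $k$-th derivative is
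\[
\det\big(\omega_{j_m}(p_n)\big)\,\kappa(p_1)\wedge\dots\wedge\kappa(p_k)\wedge w_I .
\]
On the span of the monomials of degree $k$ in the $b_j'$, this derivative is injective for $k\ne1$. For $k=1$ its kernel is spanned by the $\gamma\wedge a_i$, which vanish in $V$. The lemma follows.
\end{proof}

For $q\in C$, define
\[
M_q=\Coker\big(\Sym^2\rH^0(K(-q))\to\rH^0(K^2(-2q))\big).
\]

\begin{proposition}\label{symbol}
Let $C$ be a non-hyperelliptic curve of genus $g\ge4$.
\begin{enumerate}
\item We have $R_k=0$ for $k\ge4$.
\item There are canonical linear maps $\ob_q\colon R_2\to K_q^2\otimes M_q^\vee$, for $q\in C$, whose common kernel $R_2'$ contains $L_2$ with codimension at most one.
\item If $\Phi\in R_3$ and $\Phi(-,-,q)\in R_2'$ for all $q\in C$, then $\Phi\in L_3$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By symmetry, $\kappa(p_i)\wedge\Phi(p_1,\dots,p_k)=0$ for all $i$. An element of $\wedge^3W$ that is killed by four independent vectors is zero.

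(2) Write $\Phi(p,q)=\kappa(p)\wedge D(p,q)$ with $D\in E\otimes\rH^0(K^2)\otimes\wedge^2W$. By symmetry,
\[
\kappa(q)\wedge\kappa(p)\wedge D(p,q)=0.
\]
Fix $q$ and put $W_q=W/\langle\kappa(q)\rangle=\rH^0(K(-q))^\vee$. As $K(-q)$ is globally generated, $K^{-1}(q)$ is a subbundle of $W_q\otimes\OO_C$; call the quotient $Q_q$. The image of $D(-,q)$ in $E\otimes\wedge^2W_q$ is killed by $\kappa\wedge-$. Up to the factor $K_q^2$, it is therefore a section of $K\otimes K^{-1}(q)\otimes Q_q=Q_q(q)$. Consider the sequence
\[
0\to K^{-1}(2q)\to W_q\otimes\OO_C(q)\to Q_q(q)\to0.
\]
Together with Serre duality it gives $\rH^0(Q_q(q))/W_q=M_q^\vee$. Let $\ob_q(\Phi)$ be the class of $D(-,q)$. It does not depend on $D$, since $\operatorname{Ker}(\mu)=\kappa\wedge W$. It vanishes if and only if $D(-,q)$ lies in
\[
\mathcal D_q=\big\{\,p\mapsto\kappa(p)\wedge w+\kappa(q)\wedge v(p)\ \big|\ w\in W,\ v\in E\otimes W\big\}\subset E\otimes\wedge^2W .
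\]
In particular, $L_2\subset R_2'$.

Suppose that $\kappa(p)\wedge w+\kappa(q)\wedge v(p)=0$ for all $p$. Reducing modulo $\kappa(q)$ shows that $w=c\,\kappa(q)$ for a scalar $c$, and then $v\equiv c\,\kappa$ modulo $\kappa(q)$. So the $\mathcal D_q$ form a subbundle $\mathcal D$ of $E\otimes\wedge^2W\otimes\OO_C$, with a presentation
\[
0\to K^{-1}\to(W\otimes\OO_C)\oplus(E\otimes K^{-1}\otimes Q)\to\mathcal D\to0 .
\]
If $\Phi\in R_2'$, then $D\in\rH^0(K^2\otimes\mathcal D)$. The obstruction to lifting $D$ to the middle term lies in $\rH^1(K)=\CC$. It thus suffices to prove that $\Phi\in L_2$ whenever $D$ lifts.

The map $E\otimes W\to\rH^0(K\otimes Q)$ given by \eqref{euler} is onto, because $\rH^1(\OO_C)\to W\otimes\rH^1(K)$ is an isomorphism. Hence, if $D$ lifts, then $\Phi(p,q)=\kappa(p)\wedge\kappa(q)\wedge v(p,q)$ for some $v\in E\otimes E\otimes W$. As $\Phi$ is symmetric, we may replace $v$ by its antisymmetric part. So $\Phi\in L_2$.

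(3) Elements of $L_2$ vanish on the diagonal of $C^2$. By (2), for fixed $p$ the vectors $\Phi(p,p,q)$ therefore span a subspace of $\wedge^3W$ of dimension at most one. If this subspace were a line, it would be killed by $\kappa(q)$ for general $q$, and hence by all of $W$. This is impossible since $g\ge4$. Thus $\Phi$ vanishes on the diagonals of $C^3$.

As in (1), we have $\Phi=v\cdot\kappa(p_1)\wedge\kappa(p_2)\wedge\kappa(p_3)$ for an antisymmetric rational section $v$ of $K\boxtimes K\boxtimes K$. The triple product vanishes to order one along the diagonals. Its other zeros are divisors in a $g^1_3$. These have codimension at least two in $C^3$, because $C$ carries only finitely many such pencils. So $v$ is regular, and $v\in\wedge^3E$.
\end{proof}

The next argument is the one that Nomizu used to extend Killing fields \cite{Nom60}.

\begin{lemma}\label{extension}
The space $\cS(\TT)$ is finite-dimensional, and every germ of $\cS$ extends to $\TT$.
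\end{lemma}

\begin{proof}
Locally, \eqref{pde} reads $B\,df=0$ for a holomorphic matrix $B$ with kernel $R_1$. Differentiate three times. Since $R_4=0$ at every point, this expresses the fourth derivatives of $f$ as holomorphic linear combinations of lower ones. So on a small coordinate ball, the vector $u$ of derivatives of order at most three satisfies $du=\Omega u$, for a holomorphic matrix of one-forms $\Omega$ independent of $f$. Integration along line segments extends any germ of $u$ holomorphically to the ball. The extension of $f$ satisfies \eqref{pde} by the identity theorem. Thus $\cS$ is a local system of finite rank on the simply connected manifold $\TT$.
\end{proof}

\subsection{Solutions with finite monodromy}
Let $\cS_\fin\subset\cS(\TT)$ be the subspace of sections whose class in $\cS(\TT)/V_\CC$ has a finite $\Gamma$-orbit. Given $\tilde\nu\in\cS(\TT)$ and $t\in\TT$, subtract a flat solution so as to obtain a solution of order at least two at $t$. By Lemma \ref{flat}, this is possible, and the second derivative gives a well-defined class
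\[
\delta_t\tilde\nu\in R_2/L_2.
\]
This is a form of the infinitesimal invariant of Griffiths.

\begin{lemma}\label{obvanishes}
For $t$ in a dense open subset of $\TT$, we have $\delta_t(\cS_\fin)\subset R_2'/L_2$.
\end{lemma}

\begin{proof}
Let $g\ge5$, and suppose that $C$ is neither trigonal nor a plane quintic. By Petri's theorem \cite[Chapter III, \S3]{ACGH85}, the ideal of the canonical curve is generated by $\binom{g-2}2$ independent quadrics. Being singular at $q$ therefore imposes $g-2$ conditions on them. So the image of $\Sym^2\rH^0(K(-q))$ has dimension
\[
\tbinom g2-\tbinom{g-2}2+(g-2)=3g-5=h^0(K^2(-2q)).
\]
Thus $M_q=0$ for all $q$, and $R_2'=R_2$.

Now let $g=4$. The net $|K(-q)|$ has no base points and has degree five, so it does not map $C$ into a conic. Hence $\dim M_q=7-6=1$, and the $M_q$ form a line bundle $\mathcal M$ on the universal curve. Let $\mathcal K$ be the relative canonical bundle. The above constructions are canonical and work in families. So $(t,q)\mapsto\ob_q(\delta_t\tilde\nu)$ is a holomorphic section of $\mathcal L=\mathcal K^2\otimes\mathcal M^\vee$. If $\tilde\nu\in\cS_\fin$, this section is invariant under a subgroup of finite index in $\Gamma$. We claim that it is zero.

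The curves without automorphisms form an open subset of the Satake compactification of $M_4$ whose complement has codimension two. A general point of $M_4$ thus lies on a smooth complete curve in this open set. Over a finite \'etale cover $Y$ of that curve, our section gives a section of $\mathcal L$ on the projective surface $\pi\colon\mathcal C\to Y$. Let $\lambda$ be the Hodge class, which has positive degree on $Y$. We use the standard facts \cite{HM98} that $\mathcal K$ is nef, that $(\mathcal K\cdot\mathcal K)=12\deg\lambda$, and that $c_1(\pi_*\mathcal K^2)=13\lambda$.

The bundles on $\mathcal C$ with fibres $\rH^0(K(-q))$ and $\rH^0(K^2(-2q))$ have first Chern classes $\lambda-\mathcal K$ and $13\lambda-5\mathcal K$. Therefore
\[
c_1(\mathcal M)=(13\lambda-5\mathcal K)-4(\lambda-\mathcal K)=9\lambda-\mathcal K,\qquad c_1(\mathcal L)=3\mathcal K-9\lambda .
\]
It follows that $(\mathcal L\cdot\mathcal K)=(36-54)\deg\lambda<0$. So $\mathcal L$ has no non-zero section on $\mathcal C$, which proves the claim.
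\end{proof}

\begin{proposition}\label{rankone}
We have $\dim\cS_\fin/V_\CC\le1$.
\end{proposition}

\begin{proof}
Choose $t$ as in Lemma \ref{obvanishes}, such that the space of $2$-jets at $t$ of elements of $\cS_\fin$ has maximal dimension. Near $t$, these spaces form a subbundle $\mathcal J$ of the bundle of $2$-jets. By Proposition \ref{symbol}(2), it suffices to show that any $\tilde\nu\in\cS_\fin$ with $\delta_t\tilde\nu=0$ is flat.

After subtracting a flat solution, $\tilde\nu$ has order at least three at $t$. Let $\Phi\in R_3$ be its third derivative. The $2$-jet of $\tilde\nu$ is a section of $\mathcal J$ that vanishes at $t$, so its derivatives at $t$ lie in $\mathcal J_t$. Thus each $\Phi(-,-,q)$ is the second derivative of an element of $\cS_\fin$ of order at least two at $t$, and so lies in $R_2'$. By Proposition \ref{symbol}(3), we have $\Phi\in L_3$. Subtracting another flat solution, we get a solution of order at least four. It vanishes by Proposition \ref{symbol}(1).
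\end{proof}

\section{One-cycles on generic complex Jacobians}\label{sec:complex}

We now pass from Proposition \ref{rankone} to the integral statement of Theorem \ref{complex}. For a $2$-boundary $D$ on $\Lambda_\RR/\Lambda$, let $\vol(D)\in V_\RR/V$ be the image of $\AJ(D)$. Let $\mathscr N$ be the set of maps $\nu\colon\TT\to V_\RR/V$ with the following properties:
\begin{enumerate}
\item[(a)] The map $\nu$ lifts to an element $\tilde\nu\in\cS(\TT)$.
\item[(b)] The $\Gamma$-orbit of $\nu$ is finite.
\item[(c)] There is an integer $d$ such that, for all $t$ in a dense open subset of $\TT$, we have $\nu(t)=\vol(Z_1-Z_2)$ for homologous effective one-cycles $Z_1,Z_2$ of $\theta$-degree at most $d$ on the Jacobian at $t$.
\end{enumerate}
This is a $\Gamma$-stable group. It contains the normal function $\nu_\Cer$ of the Ceresa cycle, which is $\Gamma$-invariant.

\subsection{Constant normal functions}

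\begin{lemma}\label{constant}
Every constant element of $\mathscr N$ is zero.
\end{lemma}

\begin{proof}
The lattice $P$ is spanned by the monomials in the $\alpha_i,\beta_i$ with three distinct indices, together with the elements
\[
(\alpha_i+\alpha_j)\wedge(\beta_i-\beta_j)\wedge\xi,\qquad\xi\in\{\alpha_k,\beta_k\},\quad i,j,k\text{ distinct}.
\]
All of these lie in the $\Gamma$-orbit of $\beta_1\wedge\beta_2\wedge\beta_3$. So it suffices to show that every constant $\nu\in\mathscr N$ satisfies $\nu(\beta_1\wedge\beta_2\wedge\beta_3)=0$ in $\RR/\ZZ$.

Give each Jacobian the flat metric with K\"ahler form $\theta$. At the period matrix $iyI_g$, the forms $\beta_j$ have norm $y^{-1/2}$. This matrix is a limit of period matrices of smooth curves. Hence, for every $\varepsilon>0$, there is a point $t$ in the open set of (c) at which the homomorphism
\[
u=(\beta_1,\beta_2,\beta_3)\colon\Lambda_\RR/\Lambda\to\RR^3/\ZZ^3
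\]
is $\varepsilon$-Lipschitz. Write $Z_1-Z_2=\partial\Xi$. By Wirtinger's theorem each $Z_i$ has area at most $d$, so $u_*(Z_1-Z_2)$ has mass at most $2d\varepsilon^2$.

By the isoperimetric inequality \cite[4.4.2]{Fed69}, there is a constant $c$ such that an integral $2$-cycle in $\RR^3/\ZZ^3$ of sufficiently small mass $m$ bounds an integral current of mass at most $cm^{3/2}$. Such a current differs from $u_*\Xi$ by an integer multiple of the fundamental class. So
\[
\nu(\beta_1\wedge\beta_2\wedge\beta_3)=\int_{\Xi}\beta_1\wedge\beta_2\wedge\beta_3
\]
lies within $c(2d\varepsilon^2)^{3/2}$ of an integer. Let $\varepsilon$ tend to zero.
\end{proof}

\subsection{Halving the Ceresa cycle}
For $a,b\in\Lambda$, let $Y(a,b)$ be the linear $2$-torus through $0$ spanned by $a$ and $b$. Put $D_0=\sum_iY(a_i,b_i)$. For $t\in\TT$ with curve $C$, define
\[
w(t)=\vol(C_p-D_0)\in V_\RR/V.
\]
This does not depend on $p$, and is continuous in $t$. Since $-1$ fixes $D_0$ and acts as $-1$ on $V$, we have $\nu_\Cer=2w$. Choose a continuous lift $\tilde w\colon\TT\to V_\RR$. For $h$ in the Torelli group, $h\tilde w-\tilde w\in V$ is, up to sign, the image of the fundamental class of the mapping torus of $h$. This is the Johnson homomorphism, which is surjective onto $V$; see \cite{Joh80,Joh83,Hai95}.

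The next lemma is a version of Morita's observation that half-integers are needed to extend the Johnson homomorphism to $\Gamma$ \cite{Mor93}.

\begin{lemma}\label{half}
There is no $v\in V_\RR/V$ such that $w+v$ is $\Gamma$-invariant.
\end{lemma}

\begin{proof}
We have $hw=w-\vol(h_*D_0-D_0)$. So invariance means that
\[
\vol(h_*D_0-D_0)=hv-v\qquad\text{for all }h\in\Sp(\Lambda).
\]
The subgroup $\SL_2(\ZZ)^g$ preserves $D_0$, and hence fixes $v$. As a module over this subgroup, $V$ is a direct sum of pieces, each of which is a sum of standard representations for one of the factors. Since $\SL_2(\ZZ)$ fixes only $0$ in $(\RR/\ZZ)^2$, we get $v=0$.

Now let $h$ send $a_1$ to $a_1+a_2$ and $b_2$ to $b_2-b_1$, and fix the other basis vectors. Then $h_*D_0-D_0$ is the sum of the two cycles
\[
Y(a_1+a_2,b_1)-Y(a_1,b_1)-Y(a_2,b_1),\qquad Y(a_2,b_2-b_1)-Y(a_2,b_2)+Y(a_2,b_1).
\]
Each bounds the product of a triangle and a circle. Hence
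\[
\vol(h_*D_0-D_0)=\tfrac12(a_1\wedge b_1\wedge a_2+a_2\wedge b_2\wedge b_1).
\]
This takes the value $\frac12$ on $(\alpha_1\wedge\beta_1-\alpha_3\wedge\beta_3)\wedge\alpha_2\in P$, a contradiction.
\end{proof}

\subsection{The image of the Abel--Jacobi map}

\begin{proposition}\label{cyclic}
The group $\mathscr N$ is infinite cyclic, generated by $\nu_\Cer$.
\end{proposition}

\begin{proof}
The lift $2\tilde w\in\cS_\fin$ of $\nu_\Cer$ is not fixed by the Torelli group. So it is not flat, and $\nu_\Cer$ has infinite order. Let $\nu\in\mathscr N$. By Proposition \ref{rankone}, we have
\[
\tilde\nu=c\cdot2\tilde w+v\quad\text{in }\cS(\TT),\qquad\text{with }c\in\CC,\ v\in V_\CC .
\]
For $h$ in the stabilizer $\Gamma'$ of $\nu$, which has finite index in $\Gamma$, this gives
\begin{equation}\label{cocycle}
c\cdot(2h\tilde w-2\tilde w)+hv-v\in V,\qquad\text{where }2h\tilde w-2\tilde w\in V .
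\end{equation}
Taking $h$ in the Torelli group shows that $c\in\QQ$. The imaginary part of $v$ is then fixed by $\Gamma'$, so $v\in V_\RR$. It follows that $h\nu-\nu$ is constant for every $h\in\Gamma$. By Lemma \ref{constant}, we have $\Gamma'=\Gamma$.

Now \eqref{cocycle} and the surjectivity of the Johnson homomorphism give $2c\in\ZZ$. Subtracting a multiple of $\nu_\Cer$, we may assume that $c\in\{0,\frac12\}$. Lemma \ref{half} excludes $c=\frac12$. So $\nu$ is constant, and hence zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
Spread out $C$ and the components of $Z$, in flat families, over a smooth variety defined over $\overline\QQ$. As $C$ is generic, this variety is smooth over $M_g$ at the given point. Slicing, we obtain an irreducible complex variety $B$, \'etale over the locus of curves without automorphisms, and a family of cycles over $B$ having $Z$ as a fibre.

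Let $\tilde B$ be a connected component of $B\times_{M_g}\TT$. By Lemma \ref{extension} and the identity theorem, the normal function of our family on $\tilde B$ is the pull-back of a map $\nu_Z\colon\TT\to V_\RR/V$ satisfying (a). Over a dense Zariski open subset $U\subset M_g$, the map $B\to M_g$ is finite \'etale, and the preimage $\TT_U$ of $U$ in $\TT$ is connected. So the image of $\tilde B$ contains $\TT_U$, which gives (c). Moreover, $B\times_{M_g}\TT$ has finitely many components, and the stabilizer of $\tilde B$ fixes $\nu_Z$. This gives (b).

By Proposition \ref{cyclic}, we have $\nu_Z=n\,\nu_\Cer$ for some $n\in\ZZ$. Thus $\AJ(Z)-n\AJ(C_p-C_p^-)$ maps to zero in $V_\RR/V$. It therefore equals $\gamma\wedge y=\AJ((C_p+y)-C_p)$ for some $y\in J(C)$.
\end{proof}

\section{One-cycles on real Jacobians}\label{sec:real}

We are ready to prove Theorems \ref{main} and \ref{defect}. Let $C$ be a real curve of genus $g\ge2$ with $s$ ovals, put $A=J(C)$, and return to the notation of Section \ref{sec:torsion}. We use the following facts \cite[\S\S2--3]{GH81}:
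\begin{itemize}
\item If $s\ge1$, then $r=s-1$.
\item If $s=0$ and $g$ is even, then $r=0$ and $\Pic^1_C(\RR)\ne\emptyset$.
\item If $s=0$ and $g$ is odd, then $r=1$ and $\Pic^d_C(\RR)=\emptyset$ for all odd $d$.
\end{itemize}
Recall that $y\mapsto\gamma\wedge y$ embeds $A(\CC)$ equivariantly in $\wedge^3\Lambda(1)\otimes\RR/\ZZ$. If $C$ is generic, then $A_\CC$ has Picard rank one, so its Hodge classes of degree $2g-2$ are the multiples of $\gamma$.

\subsection{The minimal class}

\begin{proof}[Proof of Theorem \ref{main}(2)]
If $s\ge1$ or $g$ is even, a real point of $\Pic^1_C$ gives an embedding $C\subset A$ over $\RR$. So $\gamma$ is algebraic, and \cite[Theorem 8.20]{dGF22} applies. The case $g=3$ is \cite[Theorem 8.3]{dGF22}.

Let $C$ be generic, with $s=0$ and $g\ge5$ odd, and let $p\in C(\CC)$. The cycle $C_p+C_{\bar p}$ is real and has class $2\gamma$. Conversely, let $Z$ be a real cycle of class $k\gamma$. By Theorem \ref{complex},
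\[
\AJ(Z-kC_p)=n\AJ(C_p-C_p^-)+\gamma\wedge y
\]
for some $n\in\ZZ$ and $y\in A(\CC)$. Put $e=[p-\bar p]$. Conjugation fixes $Z$, and sends $C_p$ and $C_p^-$ to their translates by $e$ and $-e$. Subtracting the equation from its conjugate, we find
\[
-k\,\gamma\wedge e=2n\,\gamma\wedge e+\gamma\wedge(\bar y-y).
\]
Hence $(k+2n)e=y-\bar y$. This says that $(k+2n)[p]-y$ is a real point of $\Pic_C^{k+2n}$. So $k$ is even.
\end{proof}

\subsection{Torsion classes}

\begin{lemma}\label{translates}
The space $\partial_G(\gamma\wedge A(\RR))$ has dimension $r$, unless $r=1$ and $[C(\RR)]=0$ in $\rH_1(C(\CC),\FF_2)$. In that case it is zero.
\end{lemma}

\begin{proof}
Modulo the free summand in the proof of Proposition \ref{basis}, write
\[
\gamma=\sum m_{ij}\,a_i\wedge b_j+\sum n_k\,e_k\wedge\sigma e_k.
\]
The class $\gamma$ defines an equivariant isomorphism $\Lambda^\vee(1)\cong\Lambda$. Applying $\rH^1(G,-)$ shows that $(m_{ij})$ is invertible modulo $2$. The map $y\mapsto\partial_G(\gamma\wedge y)$ factors through $\pi_0$. For $b\in\bigoplus\ZZ b_j$, it sends $b/2$ to the class of
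\[
\sum m_{ij}\,a_i\wedge b_j\wedge b+\sum n_k\,e_k\wedge\sigma e_k\wedge b .
\]
If $r\ge2$, the first sum is non-zero modulo $2$ whenever $b$ is. If $r=1$, the first sum vanishes. The map is then zero if and only if all $n_k$ are even, that is, if and only if $\gamma(\xi,\sigma\xi)$ is even for all $\xi\in\Lambda^\vee$. Finally, $\gamma(\xi,\sigma\xi)\equiv\xi([C(\RR)])$ modulo $2$, because the non-real intersection points of a loop with its conjugate come in pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{defect}]
Twice an equivariant class is the corestriction of the underlying complex class. As $\gamma$ is algebraic over $\CC$, the group $\rZ(A)$ is killed by $2$.

Suppose that $s\ge2$, and take $p\in C(\RR)$. Then $\rZ(A)$ is the quotient of $\rT(A)$ by its algebraic classes. Since $-1$ acts trivially on $\rH_1(A(\RR),\FF_2)$, Proposition \ref{basis}(2) gives $\cl(C_p-C_p^-)=0$. Let $Z$ be a homologically trivial real cycle. By Theorem \ref{complex},
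\[
\AJ(Z)=n\AJ(C_p-C_p^-)+\gamma\wedge y,
\]
and $y$ is real because the other two terms are invariant. Every real $y$ occurs, for $Z=(C_p+y)-C_p$. By Lemma \ref{compat}, the image of the algebraic classes in $\rT(A)/F^2\rT(A)$ is thus exactly $\partial_G(\gamma\wedge A(\RR))$. By Proposition \ref{basis}(3),
\[
z\ge r\left(\tbinom r2+g-r\right)-\dim\partial_G(\gamma\wedge A(\RR)).
\]
Equality holds if $F^2\rT(A)$ is algebraic. This is so for $s=2$, when the group is zero, and for $g\le5$, by Theorem \ref{small}(2). The class $[C(\RR)]$ vanishes exactly when $C(\RR)$ disconnects $C(\CC)$. So Lemma \ref{translates} gives (2) and (3).

Now let $s=0$ and let $g$ be odd. Then $\dim\rT(A)=g-1$ and $F^2\rT(A)=0$. By Theorem \ref{main}(2) and Proposition \ref{basis}(1), it suffices to show that every homologically trivial real cycle $Z$ has $\cl(Z)=0$.

We first need a real substitute for the Ceresa cycle. Let $p\in C(\CC)$, and let $\pi\colon C^{(2)}\to A$ be the real morphism $x+x'\mapsto[x+x'-p-\bar p]$. The diagonal $\Delta$ is the branch divisor of the double cover $C^2\to C^{(2)}$, so $\Delta\sim2\delta$ for a real divisor $\delta$. The cycle $\pi_*\Delta$ is a translate of $[2]_*C_p$. Hence
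\[
Z_1=\pi_*\delta-C_p-C_{\bar p}
\]
is real and homologically trivial. In the notation of Section \ref{sec:complex}, we have $[2]_*D_0=4D_0$, and $[2]$ acts as $8$ on $V$. So $2\vol(Z_1)=8w-4w=2\nu_\Cer$. This identity persists when we spread out $Z_1$. As $\mathscr N$ is torsion-free, we get $\nu_{Z_1}=\nu_\Cer$.

The class $\psi(Z_1)$ is supported on one component of $A(\RR)$, since $C^{(2)}(\RR)=C(\CC)/G$ is connected. On the other hand, every non-zero element of $\psi(\rT(A))$ is of the form $x_1u$, and so is non-zero on both components. Thus $\cl(Z_1)=0$.

By Theorem \ref{complex}, we have $\AJ(Z-nZ_1)=\gamma\wedge y$ for some $n\in\ZZ$ and $y\in A(\RR)$. Lemmas \ref{compat} and \ref{translates} now give $\cl(Z)=n\cl(Z_1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
For $g=2$, one-cycles are divisors, and we use \cite[Proposition 2.8]{BW20}. For $g=3$, we use Theorem \ref{small}(1). If $s=1$, or if $s=0$ and $g$ is even, then $r=0$. So $\rT(A)=0$, and the statement follows from Theorem \ref{main}(2). In all remaining cases, Theorem \ref{defect} gives $z>0$ for generic $C$, because $s\le g+1$.
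\end{proof}

\end{document}
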